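\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\Omb}{\overline{\Omega}}
\newcommand{\hn}{\mathcal H^{N-1}}
\newcommand{\as}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\lt}[1]{\tilde\lambda_{#1,\beta}}
\newcommand{\U}{\mathbf u}

\begin{document}
\title[Multiplicity of optimal eigenvalues]{Multiplicity of optimal Robin and Dirichlet eigenvalues with measure constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that a set minimizing the $k$-th eigenvalue of the Laplacian at fixed measure, $k\ge2$, satisfies $\lambda_{k-1}=\lambda_k$. For Robin conditions this is known in dimension $N\ge3$. Working with the sets of finite perimeter with inner cracks of Cito and Giacomini, we settle the remaining planar case, and we prove in every dimension that the deficit of an arbitrary set controls its spectral gap. For Dirichlet conditions we prove the conjecture, for every $k$ and $N$, for minimizers which are Lipschitz up to inner cracks. If $N\le4$, it is enough that the points of density one of the minimizer form an open set.
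\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\Om\subset\R^N$, $N\ge2$, be a bounded Lipschitz open set and let $\beta>0$. The Robin eigenvalues $\lambda_{1,\beta}(\Om)\le\lambda_{2,\beta}(\Om)\le\dots$ are the numbers $\lambda$, repeated with multiplicity, for which
$$
\begin{cases}
-\Delta u=\lambda u&\text{in }\Om\\
\partial_\nu u+\beta u=0&\text{on }\partial\Om
\end{cases}
$$
has a nonzero solution. The formal choice $\beta=+\infty$ gives the Dirichlet eigenvalues $\lambda_k(\Om)$.

Consider the minimization of the $k$-th eigenvalue among sets of measure $m$. Dirichlet minimizers exist among quasi-open sets, by the results of Bucur \cite{Bu} and of Mazzoleni and Pratelli \cite{MP}. Robin minimizers exist in a free discontinuity formulation due to Bucur and Giacomini \cite{BG}. For $k=2$ both problems are solved by two equal balls (see \cite{He,Ke}), so that the optimal eigenvalue is double. Computations for higher $k$ \cite{Ou,AF} support the conjecture that every minimizer satisfies
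\begin{equation}\label{eq:conj}
\lambda_{k-1}(\Om)=\lambda_k(\Om).
\end{equation}
This is Open Problem 1 in Henrot's book \cite{He}. It depends on the constraint: at fixed perimeter, the optimal second Dirichlet eigenvalue in the plane is simple \cite{BBH}.

For Robin conditions, Nahon \cite{Na} proved the analogue of \eqref{eq:conj} when $N\ge3$, and left the case $N=2$ open. For Dirichlet conditions the conjecture is, as far as we know, open even for smooth minimizers. It is known that if a smooth minimizer violates \eqref{eq:conj}, then $\lambda_k$ is simple and its eigenfunction solves
\begin{equation}\label{eq:over}
-\Delta u=\lambda_k u\ \text{ in }\Om,\qquad u=0\ \text{ and }\ |\nabla u|=\text{const}\ \text{ on }\partial\Om
\end{equation}
(see \cite[Section 2.5]{He} and \cite{EI}). As $u$ changes sign, the moving plane method does not apply. The particular case of the disk was excluded by Berger \cite{Be}.

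\vskip10pt
Our starting point is the framework introduced by Cito and Giacomini \cite{CG} to prove existence under a perimeter constraint. A domain is replaced by a couple $(\Om,\Gamma)$, formed by a set of finite perimeter and an inner crack, which carries its own Hilbert space and its own eigenvalues $\lt{j}(\Om,\Gamma)$. This class is stable under cuts along level sets, and its elements have bounded eigenfunctions which solve an equation. These two features suit our problem, since a gap below the $k$-th eigenvalue pays for the effect of any small cut on the lower eigenfunctions. If $\lambda^*$ is the optimal Robin value, we prove for every $N\ge2$ and every admissible couple that
$$
\lt{k}(\Om,\Gamma)-\lambda^*\ge c\min\{1,\lt{k}(\Om,\Gamma)-\lt{k-1}(\Om,\Gamma)\}^{13}.
$$
The Robin conjecture follows (Theorem \ref{th:robin}). The idea of removing small pieces of the region where the $k$-th eigenfunction is small comes from \cite{Na}. Our version of it needs no local decay for the energy of the lower eigenfunctions, and its constants do not depend on the geometry.

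\vskip10pt
With Dirichlet conditions, a crack along the nodal set neither raises nor lowers the optimal eigenvalue as long as the gap persists. Comparison with cracked sets then gives regularity instead of a contradiction: it reduces the problem to smooth solutions of \eqref{eq:over}. A second argument is needed, and we show that all these solutions are \emph{unstable} when $k\ge2$ (Theorem \ref{th:local}). This proves \eqref{eq:conj} for minimizers which are Lipschitz up to inner cracks (Theorem \ref{th:dir}). We do not prove the Dirichlet conjecture for arbitrary quasi-open minimizers; Remark \ref{rem:open} says what is missing.

For $N\ge3$ we test the second variation with derivatives of the $(k-1)$-th eigenfunction, in the spirit of Levine and Weinberger \cite{LW}, and we use the classical sum rule exploited by Harrell and Stubbe \cite{HS}. For $N=2$ we count Neumann eigenvalues in two incompatible ways. The upper bound uses vector fields as in Rohleder's work \cite{Ro}, and the lower bound adapts the inertia theorem for matrices \cite{OS}.

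\vskip10pt
Section \ref{sec:prel} contains the notation and the known facts we need, and Section \ref{sec:main} the statements. The cutting, regularity and stability estimates are collected in Section \ref{sec:tech}, and the theorems are deduced from them in Section \ref{sec:proofs}.

\section{Notation and preliminaries}\label{sec:prel}

\subsection{Basic notation}
We write $E^t$ for the points of density $t$ of $E$, $\partial^*E$ for its reduced boundary, and $J_v$ for the jump set of $v$. We refer to \cite{AFP} for these notions and for the spaces $SBV$ and $GSBV$. Inclusions between rectifiable sets hold up to $\hn$-negligible sets. We omit $dx$ and $d\hn$ in integrals. For a symmetric bilinear form $b$ we set $b(v):=b(v,v)$, and we call \emph{index} of $b$ the largest dimension of a subspace on which it is negative definite.

\subsection{Geometries with inner cracks}\label{sec:geom}
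Following \cite{CG}, we write $(\Om,\Gamma)\in\as(\R^N)$ if $\Om$ has finite measure and finite perimeter, and $\Gamma\subset\Om^1$ is rectifiable with $\hn(\Gamma)<+\infty$. Let $K:=\partial^*\Om\cup\Gamma$, and let $\gamma_l,\gamma_r$ be the traces on the two sides of $K$. The space $\Theta(\Om,\Gamma)$ consists of the functions $v\in SBV(\R^N)$ vanishing a.e.\ outside $\Om$, with $J_v\subset K$ and
$$
a_\beta(v):=\int_\Om|\nabla v|^2+\beta\int_K[\gamma_l(v)^2+\gamma_r(v)^2]<+\infty .
$$
The following facts are proved in \cite[Section 3]{CG}.
\begin{itemize}
\item[(a)] $(\Theta(\Om,\Gamma),a_\beta)$ is a Hilbert space, compactly embedded in $L^2(\Om)$. Its eigenvalues $\lt{j}(\Om,\Gamma)$ obey the min-max formula, and $\lt{j}(\Om,\emptyset)=\lambda_{j,\beta}(\Om)$ for Lipschitz sets.
\item[(b)] $\lt{1}(\Om,\Gamma)\ge\lambda_{1,\beta}(B)$, where $B$ is a ball with $|B|=|\Om|$.
\item[(c)] $\lt{j}(t\Om,t\Gamma)=t^{-2}\tilde\lambda_{j,t\beta}(\Om,\Gamma)\le t^{-1}\lt{j}(\Om,\Gamma)$ for $t\ge1$.
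\item[(d)] An eigenfunction $u$ with eigenvalue $\lambda$ satisfies $\|u\|_\infty\le C(N,|\Om|,\beta)\lambda^N\|u\|_2$.
\end{itemize}

In the free discontinuity formulation of \cite{BG,Na} the unknown is a function $\U=(u_1,\dots,u_k)$. Its components are linearly independent elements of $L^2(\R^N)\cap GSBV(\R^N)$, it satisfies $|\{\U\ne0\}|=m$, and the form
\begin{equation}\label{eq:relaxed}
v\mapsto\int_{\R^N}|\nabla v|^2+\beta\int_{J_\U}[\gamma_l(v)^2+\gamma_r(v)^2]
\end{equation}
is finite on their span. Let $\lambda_{1,\beta}(\U)\le\dots\le\lambda_{k,\beta}(\U)$ be the eigenvalues of this form on the span, with respect to the $L^2$ product. A \emph{relaxed minimizer} is a minimizer of $\lambda_{k,\beta}(\U)$. By \cite{BG} relaxed minimizers exist, and the minimum equals the infimum of $\lambda_{k,\beta}$ over Lipschitz sets of measure $m$.

\subsection{Almost minimizers of the Bernoulli functional}
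Given $\Lambda>0$ and a ball $B$, let
$$
J_B(v):=\int_B|\nabla v|^2+\Lambda|\{v\ne0\}\cap B|.
$$

\begin{theorem}[\bf Regularity of almost minimizers]\label{th:almost}
Let $u\in H^1(\R^N)$ satisfy $J_B(u)\le(1+Cr)J_B(v)$ whenever $B$ has radius $r\le r_0$ and $v-u\in H^1_0(B)$.
\begin{itemize}
\item[(i)] $u$ is locally Lipschitz.
\item[(ii)] At a point of $\partial\{u>0\}\cap\partial\{u<0\}$, every blow-up limit of $u$ has the form $a(x\cdot e)_+-b(x\cdot e)_-$ with $a,b>0$ and $|e|=1$.
\item[(iii)] Let $u\ge0$ in a ball $B$. If $N\le4$, or if $\{u>0\}$ is Lipschitz in $B$, then $\{u>0\}$ is of class $C^{1,\alpha}$ in $B$ for some $\alpha>0$.
\end{itemize}
\end{theorem}

David and Toro \cite{DT} prove (i), the nondegeneracy of each phase, the convergence of blow-ups to minimizers and the almost monotonicity of the Alt--Caffarelli--Friedman functional. Item (ii) is then the equality case for that functional \cite[Theorem 2.9]{PSU}. Item (iii) is the regularity theorem of De Silva and Savin \cite{DS}, the blow-ups being flat by \cite{JS} if $N\le4$ and by \cite{Ca} in the Lipschitz case.

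\section{The main results}\label{sec:main}
From now on $N\ge2$, $k\ge2$ and $m,\beta>0$. We set
$$
\lambda^*:=\inf\{\lt{k}(\Om,\Gamma):(\Om,\Gamma)\in\as(\R^N),\ |\Om|=m\}>0 .
$$

\begin{theorem}[\bf Robin conditions]\label{th:robin}
There exists $c=c(N,k,m,\beta)>0$ such that
\begin{equation}\label{eq:quant}
\lt{k}(\Om,\Gamma)-\lambda^*\ge c\min\{1,\lt{k}(\Om,\Gamma)-\lt{k-1}(\Om,\Gamma)\}^{13}
\end{equation}
for every $(\Om,\Gamma)\in\as(\R^N)$ with $|\Om|=m$. Moreover, every relaxed minimizer $\U$ satisfies
$$
\lambda_{k-1,\beta}(\U)=\lambda_{k,\beta}(\U)=\lambda^*.
$$
\end{theorem}

In particular $\lambda^*$ is also the infimum over Lipschitz sets, and the gap closes along every minimizing sequence. We have not tried to optimize the exponent.

\begin{theorem}[\bf Dirichlet conditions]\label{th:dir}
Let $\Om$ minimize $\lambda_k$ among quasi-open subsets of $\R^N$ of measure $m$. Assume that $\Om^1$ is open and, if $N\ge5$, that it is Lipschitz. Then $\lambda_{k-1}(\Om)=\lambda_k(\Om)$.
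\end{theorem}

The assumption holds if $\Om=A\setminus\Gamma$, with $A$ Lipschitz and $\Gamma$ any closed negligible set. For more regular sets, local minimality is enough.

\begin{theorem}[\bf Local minimizers]\label{th:local}
Let $\Om$ be a bounded open set of class $C^{1,\alpha}$. Assume that for every $\xi\in C_c^\infty(\R^N;\R^N)$ the function
$$
t\mapsto|\Om_t|^{2/N}\lambda_k(\Om_t),\qquad\Om_t:=(Id+t\xi)(\Om),
$$
has a local minimum at $t=0$. Then $\lambda_{k-1}(\Om)=\lambda_k(\Om)$.
\end{theorem}

\begin{remark}[\bf What remains open]\label{rem:open}
The regularity theory of Kriventsov and Lin \cite{KL2} leaves room for two kinds of singular boundary points of Dirichlet minimizers: points of density one, such as the tip of an inward cusp, and a set of codimension at least three. Theorem \ref{th:dir} does not cover cusps, nor singularities of the second kind when $N\ge5$.
\end{remark}

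\section{Cutting, regularity and stability results}\label{sec:tech}

\subsection{Cutting a Robin geometry}\label{sec:cut}
Fix $(\Om,\Gamma)\in\as(\R^N)$ with $|\Om|=m$, and let $u_1,\dots,u_k$ be its first $L^2$-orthonormal eigenfunctions. Set $u:=u_k$, $W:=\operatorname{span}\{u_1,\dots,u_{k-1}\}$ and
$$
\lambda:=\lt{k}(\Om,\Gamma),\qquad\e:=\lambda-\lambda^*,\qquad\delta:=\min\{1,\lambda-\lt{k-1}(\Om,\Gamma)\}.
$$
We assume $\e\le1$ and $\delta>0$. In this subsection constants depend only on $N,k,m,\beta$. By (d) of Section \ref{sec:geom}, there is a constant $M$ with $\|v\|_\infty\le M\|v\|_2$ on $W\oplus\R u$. For $E\subset\Om$ and $t>0$ we put
$$
G(E):=\int_E(1+|\nabla u|^2),\qquad S_t:=\Om\cap\{|u|\le t\},\qquad g(t):=G(S_t)\le C .
$$
If $E$ has finite perimeter, $\ell(E):=\hn(\partial^*E\setminus K)$ is the area of the new crack needed to detach $E$.

\begin{lemma}[\bf Small cuts]\label{lem:cut}
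There is $c_0\in(0,1)$ with the following property. If $E\subset S_s$ has finite perimeter, $s\le c_0$ and $|E|+\ell(E)\le c_0\delta$, then
$$
\delta\,G(E)\le C(\e+s^2\ell(E)).
$$
\end{lemma}

\begin{proof}
Let $\Om':=\Om\setminus E$ and $\Gamma':=\Gamma\cap(\Om')^1$, and let $a'_\beta$ be the form of $(\Om',\Gamma')\in\as(\R^N)$. For $v\in W\oplus\R u$, the function $v':=v1_{\Om'}$ is in $SBV(\R^N)$. Its jump set lies in $K\cup\partial^*E$ and avoids $(\Om')^0$, so $v'\in\Theta(\Om',\Gamma')$. On $K$, each trace of $v'$ is either zero or the corresponding trace of $v$. On $\partial^*E\setminus K$, one trace of $v'$ vanishes, and the other equals the trace of $v$ from $E$ because $v$ does not jump there. Hence
\begin{equation}\label{eq:aprime}
a'_\beta(v')\le a_\beta(v)-\int_E|\nabla v|^2+\beta\ell(E)\|v\|^2_{L^\infty(E)} .
\end{equation}
For $c_0$ small we have $M^2|E|<1$, so $v\mapsto v'$ is injective. Dilating $(\Om',\Gamma')$ to measure $m$ and using (c), we find
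$$
\lt{k}(\Om',\Gamma')\ge\lambda^*\Big(1-\frac{|E|}m\Big)^{-1/N}\ge\lambda-\e+\frac{\lambda^*}{Nm}|E| .
$$
By the min-max formula there is $v=\alpha u+w$, with $w\in W$, $\alpha\ge0$ and $\alpha^2+\|w\|_2^2=1$, such that
$$
a'_\beta(v')\ge\Big(\lambda-\e+\frac{\lambda^*}{Nm}|E|\Big)\Big(1-\int_Ev^2\Big).
$$
We have $a_\beta(v)\le\lambda-\delta\|w\|_2^2$, and $v^2\le2s^2+2M^2\|w\|_2^2$ on $E$. Thus \eqref{eq:aprime} gives
$$
\frac{\lambda^*}{Nm}|E|+\delta\|w\|_2^2+\int_E|\nabla v|^2\le\e+C(s^2+\|w\|_2^2)(|E|+\ell(E)).
$$
For $c_0$ small, the terms containing $s^2|E|$ or $\|w\|_2^2$ can be absorbed on the left, and so
$$
|E|+\delta\|w\|_2^2+\int_E|\nabla v|^2\le C(\e+s^2\ell(E)).
$$
Finally $u-v=(1-\alpha)u-w$ with $0\le1-\alpha\le\|w\|_2$, whence $\int_\Om|\nabla(u-v)|^2\le2\lambda\|w\|_2^2$. Therefore $\int_E|\nabla u|^2\le2\int_E|\nabla v|^2+4\lambda\|w\|_2^2$, and the lemma follows.
\end{proof}

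\begin{lemma}[\bf Upper bound for the sublevel sets]\label{lem:upper}
For $0<t\le c_0/2$ we have
$$
g(t)\le\frac{C\e}{\delta^3t}+\frac{Ct}{\delta^2}\,g(2t).
$$
\end{lemma}

\begin{proof}
Let $r:=c_1\delta t$, with $c_1\in(0,1)$ to be chosen. The complement of $(S_{2t})^0$ has measure $|S_{2t}|$. By Fubini's theorem there is a grid of open cubes $T$ of side $r$ such that
$$
\sum_T\hn(\partial T\setminus(S_{2t})^0)\le\frac{2N}r|S_{2t}| .
$$
By the coarea formula, for each $T$ there is $s_T\in(t,2t)$ such that $\{|u|>s_T\}$ has finite perimeter and
$$
\hn\big((T\cap\partial^*\{|u|>s_T\})\setminus K\big)\le\frac1t\int_{T\cap S_{2t}}|\nabla u| .
$$
The sets $E_T:=T\cap S_{s_T}$ are disjoint and cover almost all of $S_t$. They satisfy
$$
\sigma_T:=|E_T|+\ell(E_T)\le|T\cap S_{2t}|+\hn(\partial T\setminus(S_{2t})^0)+\frac1t\int_{T\cap S_{2t}}|\nabla u| .
$$
Consequently $\sum_T\sigma_T\le Cg(2t)/(\delta t)$. Moreover, since $N\ge2$, for $c_1$ small we have
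$$
\sigma_T\le r^N+2Nr^{N-1}+\frac{\sqrt\lambda\,r^{N/2}}t\le\frac{Cr}t\le\frac{c_0\delta}2 .
$$
Any finite family of cubes can therefore be divided into groups on which the sum of the $\sigma_T$ is at most $c_0\delta$, and at least $c_0\delta/2$ with one possible exception. There are at most $C/(\delta^2t)$ groups. We apply Lemma \ref{lem:cut}, with $s=2t$, to the union of the sets $E_T$ in each group. Summing over the groups and letting the family exhaust the grid, we obtain
$$
\delta g(t)\le\frac{C\e}{\delta^2t}+Ct^2\,\frac{g(2t)}{\delta t}.\qedhere
$$
\end{proof}

\begin{lemma}[\bf Lower bound for the sublevel sets]\label{lem:lower}
For $0<t\le1$ we have $g(t)\ge c\,\delta t^2$.
\end{lemma}

\begin{proof}
We use a truncated Picone identity. Let $h(s):=1/s$ for $|s|\ge t$ and $h(s):=s/t^2$ for $|s|\le t$. Then $h$ is bounded and Lipschitz, with $0\le sh(s)\le1$. The function $h'+h^2$ vanishes for $|s|>t$ and is at most $2/t^2$ for $|s|<t$. By the chain rule $\varphi:=u_1^2h(u)\in\Theta(\Om,\Gamma)$, and
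$$
\nabla u\cdot\nabla\varphi\le|\nabla u_1|^2+(h'(u)+h(u)^2)u_1^2|\nabla u|^2 .
$$
On each side of $K$ we have $\gamma(u)\gamma(\varphi)\le\gamma(u_1)^2$. Testing the equation of $u$ with $\varphi$ yields
$$
\lambda(1-M^2|S_t|)\le\lambda\int_\Om u\varphi=a_\beta(u,\varphi)\le a_\beta(u_1)+\frac{2M^2}{t^2}\int_{S_t}|\nabla u|^2 .
$$
Since $a_\beta(u_1)\le\lambda-\delta$, we conclude that $\delta\le Ct^{-2}g(t)$.
\end{proof}

\subsection{Cutting a Dirichlet minimizer}
In the Dirichlet setting, $(u_l)_{l\ge1}$ is an orthonormal basis of eigenfunctions of $\Om$, extended by zero, with eigenvalues $\lambda_l$. Again $u:=u_k$ and $W:=\operatorname{span}\{u_1,\dots,u_{k-1}\}$. After a dilation we assume $\lambda_k=1$, and we set
\begin{equation}\label{eq:norm}
d:=1-\lambda_{k-1},\qquad\Lambda:=\frac2{N|\Om|}.
\end{equation}
The use of a gap to gain regularity goes back to \cite{BMPV}.

\begin{proposition}[\bf Regularity in the presence of a gap]\label{pro:reg}
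Let $\Om=\Om^1$ satisfy the assumptions of Theorem \ref{th:dir}, and let $d>0$. Then $\Om$ is bounded and of class $C^{1,\alpha}$.
\end{proposition}

\begin{proof}
Minimizers are bounded by \cite{Bu}. By scaling and convexity, every quasi-open set $\Om'$ of finite positive measure satisfies
\begin{equation}\label{eq:pen}
\lambda_k(\Om')\ge(|\Om|/|\Om'|)^{2/N}\ge1+\Lambda(|\Om|-|\Om'|).
\end{equation}
In this proof constants may depend on $\Om$, and $q(f):=\int_{\R^N}(|\nabla f|^2-f^2)$.

\vskip5pt\noindent{\bf Step 1: Almost minimality.}
Let $B=B_r(x)$ with $r$ small, and let $v-u\in H_0^1(B)$ with $J_B(v)\le J_B(u)$. We compare $\Om$ with
$$
\Om':=(\Om\setminus\overline B)\cup\{v\ne0\},
$$
in which the nodal set of $v$ in $B$ has become an inner crack. Put
$$
\theta:=\Lambda(|\Om|-|\Om'|)=\Lambda(|\Om\cap B|-|\{v\ne0\}\cap B|)=O(r^N).
$$
Let $\eta$ be a logarithmic cut-off, equal to $0$ in $B_{2r}(x)$ and to $1$ outside $B_{\sqrt r}(x)$. The eigenfunctions are bounded, so $\eta u_j\to u_j$ in $H^1$ as $r\to0$, uniformly in $x$. For small $r$ the map $w\mapsto\eta w$ is thus injective on $W$, and
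$$
q(\eta w)\le-\frac d2\|\eta w\|_2^2,\qquad q(v,\eta w)=q(u,\eta w)=0 .
$$
By \eqref{eq:pen} and the min-max formula there is $(\alpha,w)\in\R\times W$, not zero, such that $q(\alpha v+\eta w)\ge\theta\|\alpha v+\eta w\|_2^2$. Young's inequality gives
$$
\alpha^2q(v)\ge\alpha^2(\theta-C\theta^2)\|v\|_2^2+\frac d4\|\eta w\|_2^2 ,
$$
so that $\alpha\ne0$. As $\|v-u\|_2\le Cr$ by Poincar\'e's inequality, we get $q(v)\ge\theta-Cr|\theta|$.

The choice $v=u$ shows that $u\ne0$ a.e.\ in $\Om$. Hence, for general $v$, we have $|\theta|\le J_B(u)+J_B(v)$, and since $q(u)=0$,
$$
J_B(u)-J_B(v)\le Cr|\theta|+\int_B(u^2-v^2).
$$
Moreover
$$
\int_B(u^2-v^2)\le2\|u\|_\infty\int_B|u-v|\le Cr\int_B|\nabla(u-v)|\le Cr(J_B(u)+J_B(v)).
$$
Thus $J_B(u)\le(1+Cr)J_B(v)$, and Theorem \ref{th:almost} applies to $u$.

\vskip5pt\noindent{\bf Step 2: Conclusion.}
By item (ii) of that theorem, every point of $\partial\{u>0\}\cap\partial\{u<0\}$ belongs to $\Om^1=\Om$. By continuity, so does every point where $u\ne0$. Hence each point of $\partial\Om$ is the center of a ball $B$ in which $u$ has one sign, say $u\ge0$. The strong maximum principle gives $\Om\cap B=\{u>0\}\cap B$, and we conclude by item (iii).
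\end{proof}

\subsection{Optimality conditions for regular Dirichlet minimizers}
In this subsection $\Om$ satisfies the assumptions of Theorem \ref{th:local}. We keep the notation \eqref{eq:norm} and assume $d>0$. The following two lemmas rest on classical shape derivatives \cite{He,HP}; we include the computations. We write $f_\nu:=\partial_\nu f$ and $f_{\nu\nu}:=\nabla^2f\,\nu\cdot\nu$, where $\nu$ is the outer normal.

\begin{lemma}[\bf First variation]\label{lem:first}
The eigenvalue $\lambda_k$ is simple, $\Om$ is connected and smooth, and $u_\nu^2=\Lambda$ on $\partial\Om$. Moreover
\begin{equation}\label{eq:iso}
\int_\Om(\partial_eu)^2=\frac1N\qquad\text{for every unit vector }e.
\end{equation}
\end{lemma}

\begin{proof}
The eigenfunctions are in $C^{1,\alpha}(\Omb)$. Let $i,j$ range over the indices with eigenvalue $1$. Since $d>0$, the right derivative of $\lambda_k(\Om_t)$ at $t=0$ is the least eigenvalue of the matrix $-\int_{\partial\Om}(u_i)_\nu(u_j)_\nu\,\xi\cdot\nu$. By minimality the matrix
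$$
\int_{\partial\Om}[\Lambda\delta_{ij}-(u_i)_\nu(u_j)_\nu]\,\xi\cdot\nu
$$
is nonnegative. Being odd in $\xi$, it vanishes. So $(u_i)_\nu(u_j)_\nu=\Lambda\delta_{ij}$ on $\partial\Om$, and comparing ranks we see that $\lambda_k$ is simple. Then $u$ is supported in one component of $\Om$, which must be the only one since $u_\nu\ne0$ on $\partial\Om$.

A $C^{1,\alpha}$ boundary on which \eqref{eq:over} holds with a nonzero constant is smooth, by the hodograph method \cite{KN} (see also the appendix of \cite{KL1}). Finally, Rellich's identity gives
$$
2\int_\Om(\partial_eu)^2=\int_{\partial\Om}u_\nu^2(x\cdot e)(\nu\cdot e)=\Lambda|\Om|=\frac2N.\qedhere
$$
\end{proof}

Let $H$ be the sum of the principal curvatures of $\partial\Om$, positive for balls, so that $\Delta f=f_{\nu\nu}+Hf_\nu+\Delta_{\partial\Om}f$ on $\partial\Om$. For $f,g\in C^\infty(\Omb)$ we define
\begin{equation}\label{eq:Q}
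Q(f,g):=\int_\Om(\nabla f\cdot\nabla g-fg)+\int_{\partial\Om}Hfg=\int_\Om(-\Delta f-f)g+\int_{\partial\Om}(f_\nu+Hf)g .
\end{equation}
For vector fields we set $Q(X):=\sum_iQ(X_i)$.

\begin{lemma}[\bf Second variation]\label{lem:second}
Let $f\in C^\infty(\Omb)$, and assume that $F:=-\Delta f-f$ is orthogonal to $u$. Then
$$
Q(f)\ge\sum_{l\ne k}\frac1{\lambda_l-1}\Big(\int_\Om Fu_l\Big)^2 .
$$
In particular $Q(f)\ge0$ if $F=0$, and the index of $Q$ is at most $k$.
\end{lemma}

\begin{proof}
Assume first $F=0$. Green's formula gives $\int_{\partial\Om}fu_\nu=0$. Hence $\phi:=-f/u_\nu=-fu_\nu/\Lambda$ has zero mean on $\partial\Om$. Choose $\xi$ equal to $\phi\nu$ on $\partial\Om$, and denote by dots the derivatives at $t=0$ of the volume $V$, of the simple eigenvalue and of its eigenfunction. Then $\dot V=\dot\lambda=0$ and $\ddot V=\int_{\partial\Om}H\phi^2$. Differentiating the boundary condition, we get
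$$
\dot u=-\phi u_\nu=f,\qquad\ddot u=-2\phi\dot u_\nu+H\phi^2u_\nu\qquad\text{on }\partial\Om .
$$
In $\Om$ we have $-\Delta\dot u=\dot u$ and $-\Delta\ddot u-\ddot u=\ddot\lambda u$. Therefore $\dot u-f\in\R u$, and
$$
\ddot\lambda=\int_{\partial\Om}\ddot u\,u_\nu=\int_{\partial\Om}(2ff_\nu+Hf^2).
$$
By minimality, $0\le\ddot\lambda+\Lambda\ddot V=2Q(f)$.

In general, let $z\in C^\infty(\Omb)$ solve $-\Delta z-z=F$ with $z=0$ on $\partial\Om$. Then $Q(f-z,z)=0$ and $Q(f-z)\ge0$. So $Q(f)\ge Q(z)$, and $Q(z)$ is the sum in the statement. This sum is nonnegative if $F$ is orthogonal to $u_1,\dots,u_k$, which bounds the index.
\end{proof}

Dilations provide an explicit negative direction for $Q$.

\begin{lemma}\label{lem:zeta}
The function $\zeta:=x\cdot\nabla u-u$ satisfies $Q(\zeta,g)=2\int_\Om ug$ for every $g\in C^\infty(\Omb)$. In particular $Q(\zeta)=-(N+2)$.
\end{lemma}

\begin{proof}
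Since $u_\nu$ is locally constant, $\nabla^2u\,\nu=u_{\nu\nu}\nu=-H\nabla u$ on $\partial\Om$. Hence $\zeta_\nu+H\zeta=0$. Moreover $-\Delta\zeta-\zeta=2u$ and $\int_\Om u\zeta=-\frac N2-1$. We conclude by \eqref{eq:Q}.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:robin}}\

\vskip5pt\noindent{\bf Step 1: The inequality.}
We use the notation of Section \ref{sec:cut}, since \eqref{eq:quant} is trivial if $\e>1$ or $\delta=0$. Let $t:=\tau\delta^3$ with $0<\tau\le2^{-7}c_0$. By Lemma \ref{lem:upper},
$$
g(2^jt)\le\frac{C\e}{\tau\delta^6}+C\tau\delta\,g(2^{j+1}t),\qquad j=0,\dots,6 .
$$
We combine these seven inequalities with $g\le C$ and with Lemma \ref{lem:lower}, obtaining
$$
c\tau^2\delta^7\le g(t)\le\frac{C\e}{\tau\delta^6}+C\tau^7\delta^7 .
$$
For a small $\tau=\tau(N,k,m,\beta)$ this gives $\e\ge c\delta^{13}$.

\vskip5pt\noindent{\bf Step 2: Relaxed minimizers.}
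Let $\U$ be a relaxed minimizer. The first $k$ eigenfunctions of any couple of measure $m$, dilated so that their joint support has measure $m$, compete with $\U$. Hence $\lambda_{k,\beta}(\U)\le\lambda^*$.

For $\rho>0$ let $v_j^\rho:=\operatorname{sgn}(u_j)\min\{(|u_j|-\rho)_+,1/\rho\}$, where $u_j$ are the components of $\U$. At a jump point of $v_j^\rho$, one trace of $|u_j|$ exceeds $\rho$. So $\hn(J_{v_j^\rho})<+\infty$ and $v_j^\rho\in SBV(\R^N)$. By the coarea formula, for a.e.\ $\rho$ the sets
$$
\Om_\rho:=\bigcup_j\{|u_j|>\rho\},\qquad\Gamma_\rho:=(\Om_\rho)^1\cap\bigcup_jJ_{v_j^\rho}
$$
form a couple in $\as(\R^N)$, with $|\Om_\rho|\le m$ and $v_j^\rho\in\Theta(\Om_\rho,\Gamma_\rho)$. Both traces of $v_j^\rho$ vanish on $\partial^*\Om_\rho\setminus J_\U$. Thus, on the span of the $v_j^\rho$, the form $a_\beta$ is bounded by \eqref{eq:relaxed}. Dominated convergence and the min-max formula give
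$$
\limsup_{\rho\to0}\lt{j}(\Om_\rho,\Gamma_\rho)\le\lambda_{j,\beta}(\U),\qquad j\le k .
$$
This remains true after dilating the couples to measure $m$. Their $k$-th eigenvalues then tend to $\lambda^*$, and by \eqref{eq:quant} so do their $(k-1)$-th eigenvalues. We conclude that $\lambda^*\le\lambda_{k-1,\beta}(\U)\le\lambda_{k,\beta}(\U)\le\lambda^*$.\qed

\subsection{Proof of Theorem \ref{th:local} for $N\ge3$}
Assume by contradiction that $d>0$. Let $w:=u_{k-1}$, with eigenvalue $\mu:=1-d$, and set
$$
p_l:=\int_\Om u_l\nabla w\in\R^N,\qquad a:=|p_k|^2 .
$$
For every unit vector $e$ we have $p_k\cdot e=-\int_\Om w\,\partial_eu$. Hence \eqref{eq:iso} gives
\begin{equation}\label{eq:a}
a\le1/N .
\end{equation}

\vskip5pt\noindent{\bf Step 1: The test field.}
On $\partial\Om$ we have $\nabla w=w_\nu\nu$, and so
$$
(\nabla^2w\,\nu+H\nabla w)\cdot\nabla w=w_\nu(w_{\nu\nu}+Hw_\nu)=0 .
$$
By \eqref{eq:Q}, $Q(\nabla w)=-d\int_\Om|\nabla w|^2=-d\mu$. Consider
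$$
X:=\nabla w+\frac d2\,\zeta\,p_k .
$$
Lemma \ref{lem:zeta} gives $Q(X)=-d\mu+2da-\frac{N+2}4d^2a$. The components of $-\Delta X-X=-d(\nabla w-u\,p_k)$ are orthogonal to $u$. Applying Lemma \ref{lem:second} to each component of $X$, and dividing the sum by $d$, we get
\begin{equation}\label{eq:stab}
-\mu+2a-\frac{N+2}4\,da\ge d\sum_{l\ne k}\frac{|p_l|^2}{\lambda_l-1}.
\end{equation}

\vskip5pt\noindent{\bf Step 2: The sum rule.}
The field $xw$ vanishes on $\partial\Om$, and $(-\Delta-\mu)(xw)=-2\nabla w$. Thus $(\lambda_l-\mu)\int_\Om xwu_l=-2p_l$. In particular $p_l=0$ when $\lambda_l=\mu$, and by Parseval's identity
$$
\sum_{\lambda_l\ne\mu}\frac{|p_l|^2}{\lambda_l-\mu}=-\frac12\int_\Om w\,x\cdot\nabla w=\frac N4 .
$$
The term $l=k$ equals $a/d$. In every other term $\lambda_l\notin[\mu,1]$, so that
$$
\frac1{\lambda_l-1}-\frac1{\lambda_l-\mu}=\frac d{(\lambda_l-1)(\lambda_l-\mu)}>0 .
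$$
The right-hand side of \eqref{eq:stab} is therefore at least $\frac{Nd}4-a$, that is,
$$
a\Big(3-\frac{N+2}4\,d\Big)\ge1-d+\frac{Nd}4>0 .
$$
The bracket is then positive, and by \eqref{eq:a} we may replace $a$ with $1/N$. Rearranging, we find
$$
3-N\ge\frac{(N-1)(N-2)}4\,d ,
$$
which is impossible for $N\ge3$.\qed

\subsection{Proof of Theorem \ref{th:local} for $N=2$}
Assume again that $d>0$. Let $\perp$ denote the counterclockwise rotation by $\pi/2$, let $\tau:=\nu^\perp$, and let a prime denote the derivative along $\partial\Om$ in the direction $\tau$. Then $\nu'=H\tau$ and $\tau'=-H\nu$. A smooth vector field $X$ satisfies $|\nabla X|^2=(\operatorname{div}X)^2+(\operatorname{curl}X)^2-2\det\nabla X$, and
$$
2\int_\Om\det\nabla X=\int_{\partial\Om}(X_1X_2'-X_2X_1')=\int_{\partial\Om}\big[H|X|^2+2(X\cdot\nu)(X\cdot\tau)'\big].
$$
The curvature thus disappears from $Q$:
\begin{equation}\label{eq:hodge}
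Q(X)=\int_\Om\big[(\operatorname{div}X)^2+(\operatorname{curl}X)^2-|X|^2\big]-2\int_{\partial\Om}(X\cdot\nu)(X\cdot\tau)' .
\end{equation}
Let $\mathcal N$ be the span of the Neumann eigenfunctions of $\Om$ with eigenvalue at most $1$, constants included, and let
$$
\mathcal N_0:=\{v\in\mathcal N:-\Delta v=v\text{ in }\Om,\ v''=-v\text{ on }\partial\Om\},\qquad n:=\dim\mathcal N-\dim\mathcal N_0 .
$$
We reach a contradiction by proving that $n\le k+2$ and $n\ge k+4$.

\vskip5pt\noindent{\bf Step 1: $n\le k+2$.}
By Lemma \ref{lem:zeta}, $\zeta$ is $Q$-orthogonal to $W$, and $Q$ is negative definite on the $k$-dimensional space $W\oplus\R\zeta$. Let $Y$ be the $Q$-orthogonal complement of this space in $C^\infty(\Omb)$. It has codimension $k$, and $Q\ge0$ on $Y$ because the index of $Q$ is at most $k$. If $f\in Y$ and $Q(f)=0$, the Cauchy--Schwarz inequality on $Y$ gives $Q(f,\cdot)=0$, whence $f_\nu+Hf=0$ on $\partial\Om$.

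Let $\mathcal X$ be the space of the fields $X=\nabla w+(\nabla v)^\perp$, with $w\in W$ and $v\in\mathcal N$ of zero mean. The two summands are orthogonal in $L^2$, so $\dim\mathcal X=k-2+\dim\mathcal N$. Since $X\cdot\tau=w'+v_\nu=0$, formula \eqref{eq:hodge} gives
$$
Q(X)=\int_\Om[(\Delta w)^2-|\nabla w|^2]+\int_\Om[(\Delta v)^2-|\nabla v|^2]\le0 ,
$$
with equality only if $w=0$ and $-\Delta v=v$.

Let now $X\in\mathcal X\cap(Y\times Y)$. Then equality holds and $Q(X_1)=Q(X_2)=0$, so that $\nabla^2v\,\nu+H\nabla v=0$ on $\partial\Om$. The normal component of this relation reads $v_{\nu\nu}+Hv_\nu=0$, that is, $v''=\Delta v=-v$. Hence $v\in\mathcal N_0$, and
$$
\dim\mathcal N_0\ge\dim\mathcal X-2k=\dim\mathcal N-k-2 .
$$

\vskip5pt\noindent{\bf Step 2: A family of forms with constant index.}
Let $V$ be the Hilbert space of the functions in $H^1(\Om)$ with trace in $H^1(\partial\Om)$. For $t>0$ we define on $V$
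$$
b_t(f):=\int_\Om(|\nabla f|^2-f^2)+t\int_{\partial\Om}(2(f')^2-f^2).
$$
These forms become coercive after adding a multiple of $\|f\|_2^2$, locally uniformly in $t$. So they have discrete spectrum in $L^2(\Om)$, and their eigenvalues are continuous in $t$.

An element $f$ of the kernel of $b_t$ solves
$$
-\Delta f=f\ \text{ in }\Om,\qquad f_\nu=t(2f''+f)\ \text{ on }\partial\Om .
$$
It is smooth: if $f\in H^j(\Om)$, then $f_\nu\in H^{j-3/2}(\partial\Om)$, so the trace is in $H^{j+1/2}(\partial\Om)$ and $f\in H^{j+1}(\Om)$. We apply Lemma \ref{lem:second} to $\partial_1f$ and $\partial_2f$. Together with \eqref{eq:hodge}, it gives
$$
0\le Q(\nabla f)=-\int_{\partial\Om}f_\nu(2f''+f)=-t\int_{\partial\Om}(2f''+f)^2 .
$$
Hence $f_\nu=2f''+f=0$ on $\partial\Om$, and $f$ is in the kernel of $b_s$ for every $s>0$. The kernel is thus independent of $t$. By the continuity of the eigenvalues, so is the index, which we call $\iota$.

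\vskip5pt\noindent{\bf Step 3: $\iota\le n$.}
Let $v\in\mathcal N_0$, and let $f\in V$ be $L^2$-orthogonal to $\mathcal N$. Then
\begin{align*}
b_t(v+f)&=\int_\Om(|\nabla f|^2-f^2)+t\int_{\partial\Om}(v^2+2vf+2(f')^2-f^2)\\
&\ge c\|f\|^2_{H^1(\Om)}-2t\int_{\partial\Om}f^2 ,
\end{align*}
with $c=c(\Om)>0$. By the trace inequality, for small $t$ the form $b_t$ is nonnegative on a subspace of codimension $n$.

\vskip5pt\noindent{\bf Step 4: $\iota\ge k+4$.}
Since $k\ge2$ and $\lambda_k=1$, the Krahn--Szeg\H o inequality \cite{He} gives $|\Om|\ge\lambda_2|\Om|\ge2\pi j_{0,1}^2>8\pi$, where $j_{0,1}>2$ is the first positive zero of the Bessel function $J_0$. By the isoperimetric inequality, the outer component of $\partial\Om$ has length $L$ with $L^2>32\pi^2$, that is,
$$
2(4\pi/L)^2<1 .
$$
So the form $\int(2(f')^2-f^2)$ is negative definite on the trigonometric polynomials of degree at most two in the arc length of this curve. Extend them linearly to a five-dimensional space $Z\subset C^\infty(\Omb)$ of functions vanishing on the other components of $\partial\Om$. For $w\in W$ and $z\in Z$ we have
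$$
b_t(w+z)\le-d\|w\|_2^2+C\|w\|_2\|z\|_2+(C-ct)\|z\|_2^2 .
$$
For large $t$ the form $b_t$ is therefore negative definite on $W\oplus Z$, which has dimension $k+4$.

Steps 3 and 4 give $n\ge k+4$, contradicting Step 1.\qed

\subsection{Proof of Theorem \ref{th:dir}}
Assume that $\lambda_{k-1}(\Om)<\lambda_k(\Om)$. Quasi every point is a Lebesgue point of a given $f\in H_0^1(\Om)$, and a Lebesgue point with nonzero value belongs to $\Om^1$. Hence $H_0^1(\Om)\subset H_0^1(\Om^1)$. Since $|\Om^1|=m$, the set $\Om^1$ is a minimizer too, and
$$
\lambda_{k-1}(\Om^1)\le\lambda_{k-1}(\Om)<\lambda_k(\Om)=\lambda_k(\Om^1).
$$
By Proposition \ref{pro:reg}, $\Om^1$ is bounded and of class $C^{1,\alpha}$. This contradicts Theorem \ref{th:local}.\qed

\end{document}
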